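\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm}

\newtheorem*{thm*}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{obs}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\htop}{h_{\mathrm{top}}}

\title[Devaney chaos on surfaces]{Devaney chaos implies topological chaos on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a homeomorphism of a compact surface has positive topological entropy whenever it has an infinite transitive set in which periodic points are dense. No assumption is made on the genus, the isotopy class or the regularity of the map. When the whole surface is such a set, we show that it splits into finitely many cyclically permuted parts with topologically mixing return maps. Both results come from a criterion that detects a pseudo-Anosov component from finitely many periodic orbits. It is a homotopical form of the proximity estimate of Passeggi and Tal for annular continua.
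\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

Two definitions of chaos are in common use in topological dynamics. One asks for positive topological entropy, and is often called \emph{topological chaos}. The other, due to Devaney \cite{devaney}, asks for transitivity and density of periodic points on an infinite space. We call an infinite compact invariant set with these two properties a \emph{Devaney set}. Deciding how these notions are related is one of the basic problems in the comparison of definitions of chaos, see \cite{li,huangye,balibreasnoha}.

The answer depends on the phase space. On the Cantor set, Weiss \cite{weiss} built a Devaney chaotic subshift with zero entropy. On the interval, two classical theorems give a complete picture. A continuous map has positive entropy exactly when it has a Devaney set \cite{li}, and a transitive map is either mixing or interchanges two subintervals on which its square is mixing \cite{bargemartin}.

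Homeomorphisms of surfaces are the natural next case. Every compact surface carries Devaney chaotic homeomorphisms \cite{aarts}, and every homeomorphism of the Cantor set, including that of Weiss, occurs as a subsystem of a surface homeomorphism. One is thus led to ask whether a surface homeomorphism with a Devaney set must have positive entropy, and whether a Devaney chaotic one must be mixing up to a finite permutation. In genus zero the first question was answered by Le Calvez and Tal \cite{forcing,lecalveztal}. To our knowledge it has remained open for general surfaces, and the second one has remained open even on the sphere.

\medskip

We answer both questions, so that the two theorems on the interval have counterparts in dimension two.

\begin{thm*}
A homeomorphism of a compact surface that has a Devaney set has positive topological entropy.
\end{thm*}

\begin{thm*}
A homeomorphism of a compact surface with dense periodic points, all of whose powers are transitive, is topologically mixing.
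\end{thm*}

The starting point is an idea of Passeggi and Tal \cite[Theorem 3.1]{pt}. Suppose that a fixed point of an annulus homeomorphism is joined to an invariant annular continuum by an arc whose first $q$ iterates stay in a disk. They observed that the prime-end rotation number of the continuum then differs from the rotation number of the point by at most $1/q$. Hence an invariant barrier cannot come close to two points that rotate differently, and this can be tested with a fixed number of iterates.

On a general surface, and for maps that may have wandering points, we have neither invariant continua nor a rotation number at our disposal. We use instead the reducing curves of the Nielsen--Thurston decomposition, which are invariant only up to isotopy, and the rates at which the map twists about them. The estimate of Passeggi and Tal survives in this form. Its decisive feature is that the number of iterates involved does not depend on the barrier. This lets us fix neighborhoods first, and only afterwards choose a periodic orbit, of uncontrolled period, that visits them.

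\smallskip

The closest earlier results are the following.

\begin{itemize}
\item \textbf{Genus zero.} Improving a theorem of Handel \cite{handelmin}, Le Calvez and Tal proved that a transitive orientation preserving homeomorphism of the sphere has positive entropy unless the complement of its fixed point set is an annulus \cite[Theorem K]{forcing}. They later showed that, apart from irrational pseudo-rotations, a transitive set with two periodic orbits forces a topological horseshoe \cite[Corollary J]{lecalveztal}. This contains our first statement in genus zero, under weaker hypotheses. These works use forcing theory for transverse foliations, and extend the structure theory of Franks and Handel \cite{frankshandel}.

\item \textbf{Finite criteria in the annulus.} Conditions for chaos that involve finitely many iterates are given in \cite{pt} for non-wandering and for dissipative maps. See also \cite{passeggipiran}.

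\item \textbf{Rotation sets in the torus.} A rotation set with non-empty interior yields a pseudo-Anosov class relative to finitely many periodic orbits \cite{llibremackay}. Mixing has been deduced from rotational hypotheses by Addas-Zanata for transitive smooth maps \cite{addas}, and by Kocsard for minimal homeomorphisms \cite{kocsard}. We make no rotational hypothesis.

\item \textbf{Smooth maps.} By Katok's theorem \cite{katok}, a $C^{1+\alpha}$ surface diffeomorphism with positive entropy has a horseshoe, and hence a Devaney set. Our first statement is the converse.
\end{itemize}

\subsection{The main topological concept.}\label{ss.concept}

Let $f$ be an orientation preserving homeomorphism of a closed oriented surface $S$, and let $P$ be a finite invariant set with at least three points. The Nielsen--Thurston theory cuts $S\setminus P$ into \emph{pieces}, on each of which the first return of $f$ is, up to isotopy, of finite order or pseudo-Anosov. We say that $P$ is a \emph{pseudo-Anosov set} if some piece is of the second type, and that $P$ is \emph{tame} otherwise.

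Assume that $P$ is tame. Then some power of $f$ is isotopic, relative to $P$, to a possibly empty product of powers of Dehn twists about disjoint curves. We call $n\geq1$ \emph{admissible} if $f^n$ has this form and all the exponents have absolute value at least $7$. Admissible integers always exist. Two points $x,x'\in P$ are \emph{separated} if no iterate of $x$ is a puncture of the same piece as $x'$. This condition takes the place of having different rotation numbers.

An \emph{$n$-neighborhood} of $x\in P$ is a connected open set $U\ni x$ such that
\[
U\cup f^n(U)
\]
lies in an open topological disk containing no point of $P$ other than $x$. If $n$ is admissible, then $f^n(x)=x$, so every sufficiently small connected neighborhood of $x$ qualifies. These sets play the role of the $N$-disjoint pairs of neighborhoods of \cite{pt}.

\subsection{Results.}

Surfaces are always connected. In Theorems A and C they may have boundary and need not be orientable.

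\begin{thmA}
Let $f$ be a homeomorphism of a compact surface $M$ having a Devaney set $\Lambda$. Then
\[
\htop(f)>0\qquad\text{and}\qquad\limsup_{n\to\infty}\frac1n\log\#\mathrm{Fix}(f^n)>0 .
\]
If $M$ is closed and oriented of genus $g$ and $f$ preserves the orientation, then $\Lambda$ contains a pseudo-Anosov set formed by at most $4g+4$ periodic orbits.
\end{thmA}

\begin{obs}
The entropy need not be carried by $\Lambda$, as one sees by embedding the subshift of Weiss in a horseshoe. Theorem A says that this subshift is not a subsystem of any surface homeomorphism with zero entropy. Neither half of Devaney's definition suffices alone, as shown by irrational rotations and by integrable twist maps.
\end{obs}

Together with \cite{katok}, this gives the analogue of the characterization known for the interval.

\begin{cor}
A $C^{1+\alpha}$ diffeomorphism of a closed surface, $\alpha>0$, has positive topological entropy if and only if it has a Devaney set.
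\end{cor}

Theorem A is deduced from the following criterion, which involves only finitely many orbits and requires no recurrence hypothesis.

\begin{thmB}
Let $f$ be an orientation preserving homeomorphism of a closed oriented surface, let $P_0$ be a tame set, and let $n$ be admissible for $P_0$. Let $U,U'$ be $n$-neighborhoods of two separated points $x,x'\in P_0$. If a periodic orbit $Q$ meets both $U$ and $U'$, then $P_0\cup Q$ is a pseudo-Anosov set.
\end{thmB}

Our last result concerns maps that are chaotic on the whole surface.

\begin{thmC}
Let $f$ be a transitive homeomorphism of a compact surface $M$ with dense periodic points. Then $M$ is the union of finitely many closed sets $M_0,\dots,M_{r-1}$, with pairwise disjoint non-empty interiors, such that:
\begin{itemize}
\item $f(M_i)=M_{i+1}$, with indices taken modulo $r$;
\item $f^r|_{M_i}$ is topologically mixing for every $i$.
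\end{itemize}
In particular, if all powers of $f$ are transitive, then $f$ is topologically mixing.
\end{thmC}

\subsection{Organization of the paper}

In Section \ref{s.prelim} we fix notation and state the published results that are used. Section \ref{s.twist} proves two estimates on twist rates, the first of which is the homotopical version of the estimate of Passeggi and Tal. Theorems A and B follow in Section \ref{s.AB}. Section \ref{s.C} applies the same principle to pseudo-Anosov pieces and obtains Theorem C.

\section{Topological and Dynamical preliminaries}\label{s.prelim}

\subsection{Topological Preliminaries}

Throughout this subsection, $S$ is a closed oriented surface of genus $g$, $f$ is an orientation preserving homeomorphism of $S$, and $P$ is a finite invariant set with at least three points. A reference for the facts quoted without citation is \cite{farbmargalit}.

\subsubsection{Curves and Arcs.}

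We write $S_P=S\setminus P$ and give it a complete hyperbolic metric of finite area, with universal covering $\HH^2$. A \emph{curve} is a simple closed curve. It is \emph{essential} in $S_P$ if it does not bound a disk containing at most one point of $P$. An \emph{arc} is an embedded segment of $S$ that meets $P$ exactly at its two endpoints.

Essential curves and arcs have geodesic representatives, and disjoint ones have disjoint or equal representatives. An arc \emph{crosses} a curve if their geodesic representatives intersect. Each lift of the interior of an arc converges at both ends to parabolic points of $\partial\HH^2$. Each lift of $f|_{S_P}$ induces an orientation preserving homeomorphism of $\partial\HH^2$, which depends only on its action on the deck group and describes how these endpoints move.

\subsubsection{The Nielsen--Thurston Decomposition.}

Let $\C(P)$ be the canonical reduction system of the mapping class of $f$ on $S_P$. It is a finite, possibly empty, family of disjoint and pairwise non-isotopic essential curves. Up to isotopy, it is preserved by every homeomorphism that preserves $P$ and commutes with $f$. The \emph{pieces} of $P$ are the components of the complement in $S_P$ of the geodesics of $\C(P)$. The first return class of each piece is either pseudo-Anosov or represented by a homeomorphism of finite order. An arc or essential curve \emph{enters} a piece if its geodesic representative meets it. A curve with periodic isotopy class enters no pseudo-Anosov piece.

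A \emph{multitwist} is a product of powers of Dehn twists $D_c$ about disjoint, non-isotopic essential curves. Such an expression is unique once zero exponents are discarded. The set $P$ is tame if and only if, for some $k\geq 1$, the class of $f^k$ is a multitwist. In that case
\begin{equation}\label{e.multi}
[f^k]=\prod_{c\in\C(P)}D_c^{\,e_c},\qquad e_c\neq0 .
\end{equation}
The \emph{twist rate} of $c\in\C(P)$ is
\[
t_P(c)=e_c/k .
\]
By uniqueness, it does not depend on $k$, and $t_P(f(c))=t_P(c)$. Forgetting marked points sends multitwists to multitwists. Hence a finite invariant set that contains a pseudo-Anosov set is again pseudo-Anosov.

\begin{lemma}\label{l.periods}
If $P$ is tame and its points have more than $4g+2$ different periods, then $P$ contains two separated points.
\end{lemma}

\begin{proof}
Otherwise one piece $\Sigma$ has a puncture in every orbit of $P$. Represent its first return class by a homeomorphism $R$ of finite order. Adding a point at each end of $\Sigma$, we regard $R$ as a map of a closed surface of genus $g'\leq g$. The $f$-period of a puncture of $\Sigma$ is its $R$-period multiplied by the period of $\Sigma$.

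If $g'=0$, then $R$ is conjugate to a rotation and has at most two periods. If $g'=1$, then $R$ is conjugate to a translation or has order at most $6$. If $g'\geq2$, then $R$ has order at most $4g'+2$ by Wiman's theorem. In all cases there are at most $4g+2$ periods, a contradiction.
\end{proof}

\subsubsection{Uniform Filling.}

In the next statement, an essential arc of a surface of finite type is a properly embedded line that is not isotopic into an end.

\begin{prop}[Masur--Minsky]\label{p.mm}
For every $B\geq1$ there exists $n_0(B)$ with the following property. Let $\phi$ be a pseudo-Anosov class on an oriented surface of genus at most $B$ with at most $B$ ends, and let $a$ be an essential arc or curve. If $n\geq n_0(B)$, then no essential arc or curve has zero intersection number with both $a$ and $\phi^n(a)$. In particular $a$ and $\phi^n(a)$ have positive intersection number.
\end{prop}

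Indeed, by \cite[Proposition 3.6]{mm1}, the class $\phi^n$ moves every vertex of the curve graph a distance at least $\kappa n$, where $\kappa>0$ depends only on the surface. For the once-punctured torus and the four-punctured sphere the same holds in the Farey graph. By \cite[Lemma 2.2]{mm2}, one can equivariantly assign curves to arcs so that disjoint arcs or curves go to curves at bounded distance. Only finitely many surfaces occur for each $B$.

\subsection{Dynamical Preliminaries}

\subsubsection{Devaney Sets.}

A homeomorphism $f$ of a compact metric space is \emph{transitive} if, for all non-empty open sets $U,V$, one has $f^n(U)\cap V\neq\emptyset$ for some $n\geq1$. It is \emph{topologically mixing} if this holds for all sufficiently large $n$.

\begin{lemma}\label{l.devaney}
A Devaney set $\Lambda$ contains periodic points of infinitely many periods. Given finitely many non-empty relatively open subsets of $\Lambda$, some periodic orbit in $\Lambda$ meets all of them. In particular, $\Lambda$ is a Hausdorff limit of periodic orbits contained in $\Lambda$.
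\end{lemma}

\begin{proof}
If there were finitely many periods, a power of $f$ would be the identity on $\Lambda$, and transitivity would make $\Lambda$ a single finite orbit. For the second claim, transitivity and induction show that the open set of points whose orbit meets all the given sets is non-empty. It therefore contains a periodic point.
\end{proof}

We also use the following fact about regular periodic decompositions \cite{banks}.

\begin{prop}\label{p.banks}
Let $f$ be a transitive homeomorphism of a compact surface $M$ and let $L\geq1$. There are a divisor $r$ of $L$ and sets $M_0,\dots,M_{r-1}$ covering $M$, each equal to the closure of its interior and with pairwise disjoint interiors, such that $f(M_i)=M_{i+1}$ modulo $r$ and $f^L|_{M_i}$ is transitive.
\end{prop}

\subsubsection{Pseudo-Anosov Sets.}

The next statement is the isotopy stability of pseudo-Anosov dynamics, which goes back to Thurston and Handel. See \cite{handelshadow}, \cite[Section 7]{boylandsurvey} and \cite{boylandstab}.

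\begin{thm}\label{t.pa}
If an orientation preserving homeomorphism $f$ of a closed oriented surface has a pseudo-Anosov set, then $\htop(f)>0$ and $\limsup_n\frac1n\log\#\mathrm{Fix}(f^n)>0$.
\end{thm}

\subsubsection{Reduction to Closed Oriented Surfaces.}\label{sss.red}

Let $f$ be a homeomorphism of a compact surface $M$. Let $\hat M=M$ if $M$ is orientable, and let $\hat M$ be the orientation double covering otherwise. Collapsing each boundary circle of $\hat M$ to a point gives a closed oriented surface $S$. The lifts to $\hat M$ of the powers of $f$ induce an abelian group $G$ of homeomorphisms of $S$. We denote by $h\in G$ the square of a lift of $f$, which preserves the orientation.

Entropy is unchanged by finite coverings and does not increase under factors, so $\htop(h)\leq2\htop(f)$. Moreover, $\#\mathrm{Fix}(h^n)$ exceeds $2\,\#\mathrm{Fix}(f^{2n})$ by at most the number of collapsed circles. A periodic orbit of $f$ gives rise in $S$ to a single orbit of $G$, which is the union of at most four orbits of $h$.

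\section{Results on Twist Rates of Reducing Curves}\label{s.twist}

In this section $f$ is an orientation preserving homeomorphism of a closed oriented surface $S$. We prove two results. The first says that an arc crossing a strongly twisted curve cannot remain small under iteration.

\begin{thm}\label{t.proximal}
Let $P$ be tame, let $c\in\C(P)$, and let $n\geq1$ be such that $f^n$ preserves the oriented isotopy class of $c$. Let $\sigma$ be an arc crossing $c$. If
\[
|t_P(c)|>\frac2n,
\]
then $(\sigma\cup f^n(\sigma))\setminus P$ contains a loop freely homotopic to $c$ in $S_P$.
\end{thm}

This is modeled on \cite[Theorem 3.1]{pt}. Comparing an arc with its iterates is also the usual way of estimating fractional Dehn twist coefficients, see \cite{hkm}. What we need here is the loop in the conclusion, because it can still be detected after marked points have been forgotten.

Adding marked points may split a reducing curve into many parallel copies, each with a small twist rate, as happens for an integrable twist map. The second result says that a single orbit cannot do this, whatever its period.

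\begin{thm}\label{t.three}
Let $P_0$ and $P=P_0\cup Q$ be tame, where $Q$ is one periodic orbit. For $c\in\C(P_0)$, let $\C_c$ be the set of curves of $\C(P)$ that are isotopic to $c$ in $S_{P_0}$. Then:
\begin{enumerate}
\item some $c'\in\C_c$ satisfies $|t_P(c')|\geq\frac13|t_{P_0}(c)|$;
\item if $f^n$ preserves the oriented isotopy class of $c$ in $S_{P_0}$, then it preserves the oriented isotopy class in $S_P$ of each curve of $\C_c$.
\end{enumerate}
\end{thm}

\subsection{Proof of Theorem \ref{t.proximal}}

Take $c$ to be a geodesic. Let $\tilde c\subset\HH^2$ be a lift of $c$ and let $T$ generate its stabilizer in the deck group. The endpoints of $\tilde c$ divide $\partial\HH^2$ into two open intervals $I_-$ and $I_+$. We identify each of them with $\R$ in such a way that $T$ acts by $\xi\mapsto\xi+1$.

By hypothesis, $f^n$ has a lift $F$ that commutes with $T$. It acts on $I_-$ and $I_+$ by increasing homeomorphisms commuting with $T$, which have translation numbers $\tau_-$ and $\tau_+$. We claim that
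\begin{equation}\label{e.tau}
|\tau_+-\tau_-|=n\,|t_P(c)| .
\end{equation}

Two lifts commuting with $T$ differ by a power of $T$, so $\tau_+-\tau_-$ does not depend on the choice of $F$. It is multiplied by $k$ when $n$ is replaced by $kn$. It is therefore enough to verify \eqref{e.tau} for a multitwist supported in thin annuli, with exponent $e$ about $c$. Choose the lift that is the identity on the lifted piece adjacent to $\tilde c$ on the side of $I_-$, away from the annuli. On the lifted piece adjacent to the other side it agrees with $T^{\pm e}$. These two lifted pieces have limit points in $I_-$ and $I_+$ respectively. Hence $\tau_-=0$ and $\tau_+=\pm e$, which proves the claim.

Exchanging the names of the intervals if necessary, assume that $\tau_-<\tau_+$. Since $\tau_+-\tau_->2$, there is an integer $j$ with
\[
\tau_-<j<j+1<\tau_+ .
\]
As $\sigma$ crosses $c$, its interior has a lift $\tilde\sigma$ with endpoints $a\in I_-$ and $b\in I_+$. For $i\in\{j,j+1\}$, the inequalities $\tau_-<i<\tau_+$ give
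\[
F(a)<T^i(a)\qquad\text{and}\qquad F(b)>T^i(b).
\]
Thus the endpoints of $F(\tilde\sigma)$ and those of $T^i(\tilde\sigma)$ alternate on $\partial\HH^2$, and these two lines meet.

Choose $u\in F(\tilde\sigma)\cap T^j(\tilde\sigma)$ and $v\in F(\tilde\sigma)\cap T^{j+1}(\tilde\sigma)$. Follow $F(\tilde\sigma)$ from $u$ to $v$, and then $T^{j+1}(\tilde\sigma)$ from $v$ to $T(u)$. This path projects to the required loop. \qed

\subsection{Proof of Theorem \ref{t.three}}

Write a common power of $f$ in the form \eqref{e.multi} relative to $P$ and relative to $P_0$. Forgetting the points of $P\setminus P_0$ sends the first multitwist to the second. By uniqueness,
\begin{equation}\label{e.sum}
t_{P_0}(c)=\sum_{c'\in\C_c}t_P(c') .
\end{equation}
In particular $\C_c$ is non-empty, and item (1) will follow once we show that it has at most three elements.

Replace $f$ by a homeomorphism isotopic to it relative to $P$ that permutes the curves of $\C(P)$. Let $E$ be the union of those curves of $\C(P)$ that are essential in $S_{P_0}$. This set is invariant.

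The curves of $\C_c$ are disjoint and parallel in $S_{P_0}$. Number them $c_0,\dots,c_s$, so that $c_{i-1}$ and $c_i$ bound an open annulus $A_i\subset S_{P_0}$ containing no curve of $\C_c$. A curve in $A_i$ that is essential in $S_{P_0}$ is isotopic to $c$ there, so $A_i$ is a component of $S\setminus E$. Also, $A_i$ meets $Q$, because $c_{i-1}$ and $c_i$ are not isotopic in $S_P$.

Suppose that $s\geq3$. Since $Q$ is a single orbit, some iterate $f^l$ sends a point of $A_1$ into $A_2$, and then $f^l(A_1)=A_2$. So $f^l$ preserves the isotopy class of $c$ in $S_{P_0}$. It therefore permutes the annuli $A_1,\dots,A_s$ and respects their adjacency. But $A_1$ is adjacent to one of these annuli and $A_2$ is adjacent to two. This contradiction shows that $s\leq2$, and \eqref{e.sum} gives (1).

For (2), orient all the $c_i$ like $c$. The map $f^n$ permutes these oriented curves and preserves the orientation of $S$. It thus preserves their order from left to right, and so fixes each of them. \qed

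\section{Proofs of Theorems A and B}\label{s.AB}

\begin{proof}[Proof of Theorem B]
Assume for a contradiction that $P=P_0\cup Q$ is tame. With the notation of Theorem \ref{t.three}, let
\[
\mathcal{B}=\Big\{c'\in\bigcup_{c\in\C(P_0)}\C_c\ :\ |t_P(c')|>\frac2n\Big\}.
\]
This family is invariant under $f$ up to isotopy in $S_P$. Since $n$ is admissible, we have $|t_{P_0}(c)|\geq7/n$ for every $c\in\C(P_0)$. By item (1) of Theorem \ref{t.three}, the family $\mathcal{B}$ contains a curve of every $\C_c$. The class of $f^n$ on $S_{P_0}$ is a multitwist about $\C(P_0)$, so by item (2), $f^n$ preserves the oriented isotopy class of every curve of $\mathcal{B}$.

For $p,p'\in P$, write $p\sim p'$ if they lie in the same component of the complement in $S$ of the geodesics of $\mathcal{B}$. This equivalence relation is preserved by $f$.

We claim that $x\sim y$ for every $y\in Q\cap U$. If not, join $x$ to $y$ by an arc $\sigma\subset U$. It crosses some $c'\in\mathcal{B}$. Let $D$ be an open disk containing $U\cup f^n(U)$ with $D\cap P_0=\{x\}$. By Theorem \ref{t.proximal}, the curve $c'$ is freely homotopic in $S_P$, and hence in $S_{P_0}$, to a loop contained in $D\setminus\{x\}$. This is impossible because $c'$ is essential in $S_{P_0}$, and the claim follows. In the same way, $x'\sim y'$ for every $y'\in Q\cap U'$.

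Choose such points $y$ and $y'$, and write $y'=f^l(y)$. Then
\[
f^l(x)\sim f^l(y)=y'\sim x' .
\]
Selecting one curve of $\mathcal{B}\cap\C_c$ for each $c\in\C(P_0)$, we obtain a family isotopic to $\C(P_0)$ in $S_{P_0}$ that does not separate $f^l(x)$ from $x'$. So these two points are punctures of the same piece of $P_0$. This contradicts the assumption that $x$ and $x'$ are separated.
\end{proof}

The following consequence is slightly more general than what Theorem A requires.

\begin{prop}\label{p.limit}
Let $f$ be an orientation preserving homeomorphism of a closed oriented surface of genus $g$, and let $(Q_i)$ be a sequence of periodic orbits converging in the Hausdorff topology to a set $X$. Assume that $X$ contains $4g+3$ periodic orbits with pairwise different periods, and let $P_0$ be their union. Then $P_0\cup Q_i$ is a pseudo-Anosov set for all sufficiently large $i$.
\end{prop}

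\begin{proof}
This is clear if $P_0$ is a pseudo-Anosov set. If $P_0$ is tame, Lemma \ref{l.periods} provides two separated points $x,x'\in P_0$. Fix an admissible integer $n$ and $n$-neighborhoods of $x$ and $x'$. For large $i$ the orbit $Q_i$ meets both of them, and Theorem B applies.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Lemma \ref{l.devaney}, the set $\Lambda$ is the limit of periodic orbits $Q_i\subset\Lambda$, and it contains periodic points of infinitely many periods. If $M$ is closed and oriented and $f$ preserves the orientation, all the conclusions follow from Proposition \ref{p.limit} and Theorem \ref{t.pa}.

In general, take $S$ and $h$ as in \S\ref{sss.red}, and let $\hat\Lambda\subset S$ be the set induced by $\Lambda$. Each $Q_i$ gives rise to at most four orbits of $h$. After passing to a subsequence, $\hat\Lambda$ is thus the union of at most four Hausdorff limits of periodic orbits of $h$.

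The periodic points of $f$ in $\partial M$ have finitely many periods, since $\partial M$ is a finite union of circles. Hence $\hat\Lambda$ contains periodic points of $h$ with arbitrarily large periods, and so does one of the four limits. By Proposition \ref{p.limit}, the map $h$ has a pseudo-Anosov set. We conclude by Theorem \ref{t.pa} and the inequalities of \S\ref{sss.red}.
\end{proof}

\section{Proof of Theorem C}\label{s.C}

In this section $f$ is a transitive homeomorphism of a compact surface $M$ with dense periodic points. We take $S$, $G$ and $h$ as in \S\ref{sss.red}, and denote by $g$ the genus of $S$. Pieces and reduction systems refer to $h$. The main step is the following recurrence property.

\begin{thm}\label{t.return}
There exists $L\geq1$ such that, for every non-empty open set $U\subset M$, one has $f^{Ln}(U)\cap U\neq\emptyset$ for all sufficiently large $n$.
\end{thm}

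We will mark a very dense periodic orbit, and show that $U$ contains an arc entering a pseudo-Anosov piece. Otherwise this piece would have bounded topology. It would then be entered by an arc that stays small for a prescribed number of iterates, which Proposition \ref{p.mm} forbids.

\smallskip

The proof of Theorem A shows that $h$ has a pseudo-Anosov set $P_1$. Enlarging it, we may assume that $P_1$ is $G$-invariant. Fix a pseudo-Anosov piece $\Sigma$ of $P_1$ and an integer $m\geq1$ such that $h^m$ preserves $\Sigma$ up to isotopy. Fix also two curves $\gamma,\delta\subset\Sigma$ in minimal position that fill $\Sigma$. Thus they intersect, and every essential curve of $\Sigma$ has positive intersection number with one of them.

\begin{lemma}\label{l.piece}
Let $P\supset P_1$ be a finite $G$-invariant set. Then $P$ has a pseudo-Anosov piece $\Sigma'$, preserved by $h^m$ up to isotopy, that contains a copy of $\gamma\cup\delta$ isotopic to it in $S_{P_1}$.
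\end{lemma}

\begin{proof}
The curves of $\C(P)$ that are essential in $S_{P_1}$ have periodic isotopy classes there, so they do not enter $\Sigma$. We can therefore move $\gamma\cup\delta$ off these curves by an isotopy relative to $P_1$. Each of the remaining curves of $\C(P)$ bounds a disk with at most one point of $P_1$, and the maximal such disks are pairwise disjoint. A further isotopy relative to $P_1$ moves $\gamma\cup\delta$ off these disks and off $P$. Being connected, it then lies in one piece $\Sigma'$ of $P$.

The image of $\Sigma'$ under the class of $h^m$ is a piece containing a curve isotopic to $h^m(\gamma)$ in $S_{P_1}$. Since $\gamma$ and $\delta$ fill $\Sigma$, this curve meets the copy of $\gamma\cup\delta$. So the image is $\Sigma'$. Finally, $\gamma$ has infinite orbit up to isotopy in $S_{P_1}$, so its copy has infinite orbit in $S_P$. Hence $\Sigma'$ is pseudo-Anosov.
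\end{proof}

\begin{proof}[Proof of Theorem \ref{t.return}]
We show that $L=2m$ works. We may assume that $U$ is an open disk in the interior of $M$, and we fix a lift $\hat U\subset S$ of it. By transitivity there is $k\geq1$ with $U\cap f^{-k}(U)\neq\emptyset$. Set
\[
B=2g+\#P_1+2k\qquad\text{and}\qquad N=m\,n_0(B),
\]
where $n_0$ is given by Proposition \ref{p.mm}.

\medskip
\noindent\emph{Choice of a periodic orbit.}
For each $p\in\delta$ there is a curve isotopic to $\gamma$ in $S_{P_1}$ that avoids the two points $p$ and $h^N(p)$. It then avoids the closure of $V\cup h^N(V)$ for some open disk $V\subset S_{P_1}$ around $p$. By compactness, we can divide $\delta$ by distinct points $p_1,\dots,p_s$, indexed cyclically, so that for each $i$:
\begin{itemize}
\item the part of $\delta$ between $p_i$ and $p_{i+1}$ lies in an open disk $V_i\subset S_{P_1}$;
\item some curve $\gamma_i$, isotopic to $\gamma$ in $S_{P_1}$, avoids the closure of $V_i\cup h^N(V_i)$.
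\end{itemize}
Choose pairwise disjoint open disks $W_i\subset V_{i-1}\cap V_i$ with $p_i\in W_i$.

By Lemma \ref{l.devaney}, there is a periodic orbit of $f$ that has at least two points in $U$, meets $U\cap f^{-k}(U)$, and induces in $S$ a set $Q$ meeting every $W_i$. The set $Q$ is a single $G$-orbit with at least two points in $\hat U$. Moreover, some $\psi\in G$ lifting $f^k$ sends a point of $Q\cap\hat U$ into $\hat U$.

Let $P=P_1\cup Q$, and let $\Sigma'$ be given by Lemma \ref{l.piece}. The group $G$ permutes the pieces of $P$. Let $\mathcal{O}$ be the $G$-orbit of $\Sigma'$. Since $G$ is abelian, $h^m$ preserves each piece in $\mathcal{O}$ and induces a pseudo-Anosov class on it.

\medskip
\noindent\emph{Claim. Some arc contained in $\hat U$, with endpoints in $Q$, enters a piece of $\mathcal{O}$.}
\smallskip

Assume the contrary. We first bound the topology of $\Sigma'$. Any two points of $Q\cap\hat U$ are joined by an arc in $\hat U$. So none of them is a puncture of a piece of $\mathcal{O}$, and all of them lie in one component $Y$ of the complement in $S$ of the closures of these pieces. The group $G$ permutes such components, compatibly with its action on $P$, and $\psi$ fixes $Y$. The subgroup generated by $\psi$ has index at most $2k$ in $G$. Hence $Q$ is contained in at most $2k$ of these components.

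Fill in the punctures of $\Sigma'$ and shrink the result slightly, to obtain a compact subsurface of $S$. Consider its complementary components. Each one that is a disk contains a point of $P$. Thus the punctures of $\Sigma'$ and these disks together number at most $\#P_1+2k$. Any other component, of genus $g_j$ and with $b_j$ boundary curves, satisfies $b_j\leq2(g_j+b_j-1)$, while
\[
\sum_j(g_j+b_j-1)\leq g .
\]
These components therefore have at most $2g$ boundary curves in all. We conclude that $\Sigma'$ has genus at most $g\leq B$ and at most $B$ ends.

Next we find a small arc entering $\Sigma'$. Choose $y_i\in Q\cap W_i$, and join $y_i$ to $y_{i+1}$ by an arc $\sigma_i\subset V_i$. The concatenation of these arcs is freely homotopic to $\delta$ in $S_{P_1}$, and so is the concatenation of their geodesic representatives in $S_P$. The latter must meet the copy of $\gamma$ in $\Sigma'$, because $\gamma$ and $\delta$ have positive intersection number in $S_{P_1}$. Hence some $\sigma_i$ enters $\Sigma'$.

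Perturb $\gamma_i$ so that it avoids $P$. It has positive intersection number with the copy of $\delta$ in $\Sigma'$, so it also enters $\Sigma'$. By construction, $\gamma_i$ is disjoint from both $\sigma_i$ and $h^N(\sigma_i)$.

Let $a$ and $b$ be components of the intersections of $\Sigma'$ with the geodesic representatives of $\sigma_i$ and $\gamma_i$ respectively. They are essential arcs or curves of $\Sigma'$. Let $\phi$ be the class induced by $h^m$ on $\Sigma'$. Then $\phi^{n_0(B)}(a)$ is represented by a component of the intersection of $\Sigma'$ with the geodesic representative of $h^N(\sigma_i)$. So $b$ has zero intersection number with both $a$ and $\phi^{n_0(B)}(a)$. This contradicts Proposition \ref{p.mm} and proves the claim.

\medskip
\noindent\emph{Conclusion.}
Let $\alpha\subset\hat U$ be an arc entering a piece of $\mathcal{O}$. Apply Proposition \ref{p.mm} to this piece, now with a bound that may depend on $Q$. For all large $n$, the geodesic representatives of $\alpha$ and $h^{mn}(\alpha)$ cross, and so these two arcs intersect. Hence $h^{mn}(\hat U)\cap\hat U\neq\emptyset$. Projecting to $M$, we obtain $f^{2mn}(U)\cap U\neq\emptyset$.
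\end{proof}

\begin{proof}[Proof of Theorem C]
Take $L$ from Theorem \ref{t.return}, and take $r$ and $M_0,\dots,M_{r-1}$ from Proposition \ref{p.banks}. Let $U,V$ be non-empty relatively open subsets of $M_i$. Since $f^L|_{M_i}$ is transitive, there is $j\geq1$ such that $U\cap f^{-Lj}(V)$ is non-empty. As $M_i$ is the closure of its interior, this set contains a non-empty open subset $W$ of $M$. For all large $n$ we have $f^{Ln}(W)\cap W\neq\emptyset$, and therefore
\[
f^{L(n+j)}(U)\cap V\neq\emptyset .
\]
Thus $f^L|_{M_i}$ is topologically mixing. A homeomorphism with a mixing power is itself mixing, so $f^r|_{M_i}$ is mixing. Finally, if $f^r$ is transitive on $M$, then $r=1$.
\end{proof}

\end{document}
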